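# No logarithmic gain in estimating Wasserstein distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ samples from each of two distributions on $[0,1]^d$, with $d>2p$, the plug-in estimator of their Wasserstein distance $W_p$ has error $O(n^{-1/d})$. The best known minimax lower bound is $(n\log n)^{-1/d}$, and Niles-Weed and Rigollet posed the problem of closing this gap. We prove a lower bound of $n^{-1/d}/(\log\log n)^{O(1)}$ for all $p\ge1$ and $d\ge3$. Thus no estimator improves on the plug-in rate by any power of $\log n$, in contrast with entropy and total variation. We obtain the same conclusion for the cost $W_p^p$ and for distributions with separated supports. The proof shows that maximum flow is exponentially hard to approximate by polynomials, and then realizes maximum flow exactly as a Euclidean transport cost.

## 1. Introduction

For a functional $T$ of two probability measures, let
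$$\mathcal R_n(T)=\inf_{\hat T}\sup_{\mu,\nu}\mathbb E\,|\hat T-T(\mu,\nu)|.$$
Here $\hat T$ is a function of $n$ independent samples from each of $\mu$ and $\nu$, and the supremum is over measures on $[0,1]^d$. Let $\mathcal R_n^{\rm sep}(T)$ be the same risk when $\mu$ and $\nu$ are supported in the balls of radius $1/4$ about $0$ and $e_1$, respectively. As usual, $W_p^p(\mu,\nu)$ is the minimum of $\mathbb E|X-Y|^p$ over couplings, with the Euclidean norm.

### Previous results

The best known bounds, up to constants, are as follows.

| Risk | Range | Lower bound | Plug-in upper bound |
|---|---|---|---|
| $\mathcal R_n(W_p)$ | $d>2p$ | $(n\log n)^{-1/d}$ [14] | $n^{-1/d}$ [5] |
| $\mathcal R_n(W_p^p)$ | $d\ge5$ | $(n\log n)^{-\min(p,2)/d}$ [13] | $n^{-\min(p,2)/d}$ [4, 13] |
| $\mathcal R_n^{\rm sep}(W_p)$ | $d\ge5,\ p>1$ | $(n\log n)^{-2/d}$ [13] | $n^{-2/d}$ [13] |

For $W_1$, Liang [12] independently proved the weaker bound $n^{-1/d}\log\log n/\log n$. The logarithmic gap persists in the recent work of Kato and Wang [10].

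Niles-Weed and Rigollet [14] call closing the gap "an interesting and fundamental question". Their logarithm comes from a reduction from total variation estimation. There it is real: polynomial approximation makes $n$ samples as useful as $n\log n$ samples are to the plug-in estimator [7]. We show that this does not happen for Wasserstein distances.

### New result

**Theorem 1.** Fix $d\ge3$ and $p\ge1$. There is $c>0$ such that, for all sufficiently large $n$:

- **(a)** $\mathcal R_n(W_p)\ge c\,n^{-1/d}(\log\log n)^{-(p+22)}$.
- **(b)** $\mathcal R_n(W_p^p)\ge c\,n^{-\min(p,2)/d}(\log\log n)^{-(p+22)}$.
- **(c)** If $p>1$, then $\mathcal R_n^{\rm sep}(W_p)\ge c\,n^{-2/d}(\log\log n)^{-24}$.

These bounds hold even if $\mu$ is known.

In every row of the table, the correct exponent of $\log n$ is therefore zero. For example,
$$\mathcal R_n(W_p)=n^{-1/d}(\log n)^{o(1)}\qquad(d>2p).$$
We do not determine whether the remaining power of $\log\log n$ can be removed, and we have not optimized it.

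### Method

Fukuchi and Sakuma [6] characterize the difficulty of estimating additive functionals $\sum_i\phi(p_i)$ through the best polynomial approximation of $\phi$. By duality, the approximation error gives two priors with matching moments but different means of $\phi$. Independent copies of these priors give the lower bound. This idea goes back to [11, 3, 8, 16].

We apply it to a function of many variables. We construct measures for which $W_p^p$ is an affine function of $\sum_bF(\theta^b)$. Here $F(\theta)$ is the maximum flow through the subset $\theta$ of arcs of a fixed network.

Sections 2 and 3 construct a network for which degree-$D$ polynomials have normalized approximation error at least $(\log D)^{-O(1)}$. Section 4 embeds the network in Euclidean transport. Section 5 takes $D\asymp\log n$ and proves the theorem.

Several ingredients have precedents. The recursion in Section 2 is inspired by lower bounds for estimating matching size [9], especially the "delusive vertices" of [2]. Its labels resemble the support-size priors of [17]. Section 3 uses bit-fixing routes [15] and the polynomial extrapolation method from quantum query lower bounds [1, 18].

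Throughout, constants depend only on $p$ and $d$, and the integer $L$ is sufficiently large.

## 2. Two Markov kernels that look alike on trees

A *marked kernel* consists of:

- a finite probability space $(\Omega,\pi)$;
- a symmetric function $G:\Omega^2\to[0,\infty)$ with $\sum_yG(x,y)\pi(y)=1$ for every $x$;
- a *mark* in $\{0,1,2\}$ for each state.

For a finite forest $T$, the weights
$$\prod_{v\in V(T)}\pi(\tau_v)\prod_{uv\in E(T)}G(\tau_u,\tau_v)$$
define a probability distribution on states $(\tau_v)$. Deleting a leaf gives the corresponding marginal. Two marked kernels are *$q$-equivalent* if, for every forest and every set of at most $q$ of its vertices, they give the same joint law to the marks on that set.

**Lemma 2.** There are two $2^L$-equivalent marked kernels, called $+$ and $-$, both with $G\le16L$, that have the following properties.

- In the $+$ kernel there are disjoint sets $A_1,\dots,A_{2L+2}$, each of mass at least $1/(8L)$, with $G\ge1/(4L^3)$ on every $A_i\times A_{i+1}$. The set $A_1$ consists of the states of mark 1, and $A_{2L+2}$ consists of those of mark 2.
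- In the $-$ kernel there is a partition $\Omega=\Omega_1\cup\Omega_2\cup X$ with $\pi(X)\le60/L^2$ and $G=0$ on $\Omega_1\times\Omega_2$. For $i=1,2$, all states of mark $i$ lie in $\Omega_i$.

*Proof.* Put $\alpha=1/(4L)$ and $\delta=L^{-3}$.

**Labels.** Let $(t_0,\dots,t_4)=(0,\delta,\frac12,\frac34,1)$. The divided-difference weights $b_i=\prod_{j\ne i}(t_i-t_j)^{-1}$ alternate in sign and annihilate polynomials of degree at most 3. Normalize their positive and negative parts. This gives probability measures $\rho_0$ on $\{0,\frac12,1\}$ and $\rho_1$ on $\{\delta,\frac34\}$ with the same first three moments. Let $a$ be their common mean. Since $b_0=8/(3\delta)$ and $b_2+b_4\le80$,
$$\rho_0(x\ne0)\le30\delta.\tag{1}$$

**One step.** Given a marked kernel, we define a new one. It has two *hubs* $h_1,h_2$, of mass $\alpha$ each, with marks 1 and 2. Its other states have mark 0 and total mass $1-2\alpha$. They are pairs $(v,x)$, where $v\sim\pi$ and $x=(x_1,x_2)$. Given $v$, the labels are independent, with $x_i\sim\rho_1$ if $v$ has old mark $i$, and $x_i\sim\rho_0$ otherwise.

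Write $f(x)=1-\alpha(x_1+x_2)$ and define the symmetric kernel
$$G'((v,x),(v',x'))=\frac{G(v,v')f(x)f(x')}{(1-2\alpha)(1-2\alpha a)},\qquad G'((v,x),h_i)=x_i,$$
$$G'(h_i,h_i)=\frac{1-(1-2\alpha)a}{\alpha},\qquad G'(h_1,h_2)=0.$$
Every label has conditional mean $a$, so every row integrates to 1.

**The step turns $q$-equivalent kernels into $(2q+2)$-equivalent kernels.** Components of a forest are independent, so consider a tree with at most $2q+2$ specified vertices. Repeatedly delete unspecified leaves. The remaining tree has at most $2q+2$ leaves, and hence at most $q$ vertices of degree at least 4.

Fix all the new marks on this tree. This determines which vertices are sent to which hub. The other vertices span a forest $T'$. In the probability of this assignment, the label of a vertex $v\in T'$ appears in one affine factor for each incident edge of the tree. Integrating out the label gives a function of the old mark of $v$. By moment matching, this function is constant if $v$ has degree at most 3.

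The probability is therefore an expectation, under the old kernel on $T'$, of a fixed function of at most $q$ marks. It is the same for both kernels.

**Iteration.** Start from the uniform measure on two states with marks 1 and 2. Take $G\equiv1$ for $+$, and $G(x,y)=2\cdot\mathbf 1_{x=y}$ for $-$. These kernels are $0$-equivalent. After $L$ steps they are $2^L$-equivalent.

Each step multiplies inherited masses by $1-2\alpha$. It multiplies inherited kernel entries by a factor between $(1-2\alpha)^2$ and $(1-2\alpha)^{-2}$. New entries are at most $1/\alpha$. Since $(1-2\alpha)^L\ge1/2$, we get $G\le16L$.

For $+$, start with the chain formed by the two states. At each step, replace each set by its labelled version, prepend $\{h_1\}$, and append $\{h_2\}$. The new sets have mass $\alpha$, and the new consecutive entries are at least $\delta$. In the final kernel these quantities are at least $\alpha/2$ and $\delta/4$.

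For $-$, start with $X$ empty. At each step put $h_i$ in $\Omega_i$. Put $(v,x)$ in $X$ if $x_i>0$ for some $i$ different from the old mark of $v$. Otherwise let it inherit the part of $v$. This preserves $G=0$ on $\Omega_1\times\Omega_2$. By (1), each step adds at most $60\delta$ to the mass of $X$. ∎

## 3. Polynomial approximation of maximum flow

Consider a directed network with terminals $s,t$ and $M$ arcs of unit capacity. For $\theta\in\{0,1\}^M$, call an arc $e$ *open* if $\theta_e=1$. Let $F(\theta)$ be the maximum $s$–$t$ flow through open arcs.

**Proposition 3.** There is a network with $M\le2^{11L}$ arcs, without loops or isolated nodes, with the following property. There are distributions $\Pi_+,\Pi_-$ on $\{0,1\}^M$ that have the same marginal on every set of at most $D=2^L$ coordinates and satisfy
$$\mathbb E_{\Pi_+}F-\mathbb E_{\Pi_-}F\ge ML^{-20}.$$

*Proof.* Set
$$r=10L,\qquad m=2^r=D^{10},\qquad \Delta=L^6,\qquad H=L^{17}.$$

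**The network.** For each *index* $a\in\{0,1\}^r$, include the arcs
$$s\to a^{\rm in}\to a^{\rm out}\to t.$$
For each colour $i\in[H]$, add *butterfly nodes* $(i,l,z)$ with $0\le l\le r$ and $z\in\{0,1\}^r$. Add the arcs $a^{\rm out}\to(i,0,a)$ and $(i,r,a)\to a^{\rm in}$. Also add $(i,l-1,z)\to(i,l,z')$ whenever $z,z'$ agree outside coordinate $l$. Then
$$M=3m+H(2r+2)m\le21L^{18}m\le2^{11L},\qquad 0\le F\le m.$$

For $a\ne b$ and each colour, there is a unique *route* from $a^{\rm out}$ to $b^{\rm in}$ through that butterfly. It changes the bits of $a$ to those of $b$ in order. Each butterfly node, and hence each arc, lies on at most $m$ routes.

**Random inputs.** Choose a kernel from Lemma 2 and an integer $k\ge1$. Give each index an independent state $\tau_a\sim\pi$ and an independent uniform label $\sigma_a\in[k]$. Conditionally on these, select each route from $a$ to $b$ independently with probability
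$$1-\exp\Big(-\frac{\Delta}{Hm}\,G(\tau_a,\tau_b)\,k\mathbf 1_{\sigma_a=\sigma_b}\Big).$$
Open the arcs of all selected routes and all arcs $a^{\rm in}\to a^{\rm out}$. Open $s\to a^{\rm in}$ when $\tau_a$ has mark 1, and $a^{\rm out}\to t$ when it has mark 2. Close all other arcs. Write $\mathbb E_{\pm,k}$ for expectation under this law.

**Step 1: the flows differ when $k=1$.** Form a digraph on the indices, with an arc $a\to b$ when some route from $a$ to $b$ is selected. Let $F_0$ be its maximum number of vertex-disjoint paths from mark 1 to mark 2. Call a selected route *bad* if it shares a butterfly node with another selected route. Let $N$ be the number of bad routes. We claim that
$$|F-F_0|\le N.$$

Indeed, lift $F_0$ disjoint paths to the network and discard those that use a bad route. This gives $F\ge F_0-N$. Conversely, take $F$ arc-disjoint open $s$–$t$ paths. At most $N$ of them use the first arc of a bad route. Each of the others must follow every route it enters to its end. The arcs $a^{\rm in}\to a^{\rm out}$ ensure that these paths give vertex-disjoint paths in the digraph. So $F_0\ge F-N$.

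There are at most $Hm^2$ routes, and each shares butterfly nodes with at most $(r+1)m$ others. Thus
$$\mathbb E_{\pm,1}N\le Hm^2(r+1)m\Big(\frac{16L\Delta}{Hm}\Big)^2=O(m/L^2).$$

Under $-$, every path counted by $F_0$ visits an index with state in $X$. Hence $\mathbb E_{-,1}F_0\le60m/L^2$.

Under $+$, put $\beta=1/(32L)$ and $V_i=\{a:\tau_a\in A_i\}$. With probability $1-o(1)$, both of the following hold:

- Every $V_i$ has at least $3\beta m$ elements.
- There is an arc from every subset of $V_i$ of size at least $\beta m$ to every such subset of $V_{i+1}$.

The first follows from Chebyshev's inequality. Given the states, the second fails with probability at most
$$4^m\exp\big(-\beta^2m\Delta/(4L^3)\big)=4^me^{-Lm/4096}.$$

On this event, delete any set of fewer than $\beta m$ indices. By induction, at least $\beta m$ indices of each $V_i$ remain reachable from $V_1$. For the inductive step, fewer than $\beta m$ indices of $V_{i+1}$ are deleted, and fewer than $\beta m$ have no arc from the reachable part of $V_i$. Menger's theorem gives $F_0\ge\beta m$. Altogether,
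$$\mathbb E_{+,1}F-\mathbb E_{-,1}F\ge\frac m{40L}.\tag{2}$$

**Step 2: polynomials cannot detect this difference.** Suppose that a polynomial $P$ of degree at most $D$ satisfies
$$|P-F|\le\frac{m}{200L}\quad\text{on }\{0,1\}^M.\tag{3}$$
Then $|P|\le2m$ on the cube. Write $P=\sum_{|I|\le D}p_I\prod_{e\in I}(1-\theta_e)$ there. Möbius inversion gives $|p_I|\le2m\,2^{|I|}$, so
$$\sum_I|p_I|\le2m(2M+1)^D.\tag{4}$$

Given the states and labels, the probability that all arcs of $I$ are closed is $\chi_Ie^{-Y_I}$. Here $\chi_I\in\{0,1\}$ depends only on the marks of at most $D$ fixed indices, and
$$Y_I=\sum_{a\ne b}\omega_{ab}\,G(\tau_a,\tau_b)\,k\mathbf 1_{\sigma_a=\sigma_b}.$$
The coefficient $\omega_{ab}$ is $\Delta/(Hm)$ times the number of routes from $a$ to $b$ that meet $I$. In particular,
$$\omega_{ab}\le\Delta/m,\qquad \sum_{a\ne b}\omega_{ab}\le D\Delta/H\le D.$$

Expand $Y_I^j$ over sequences $\Gamma$ of $j$ ordered pairs, each sequence viewed as an undirected multigraph. Let $\operatorname{cyc}(\Gamma)$ be its number of edges, minus its number of vertices, plus its number of components. Averaging over the labels gives
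$$\mathbb E_{\pm,k}[\chi_IY_I^j]=\sum_\Gamma k^{\operatorname{cyc}(\Gamma)}\Big(\prod_{ab\in\Gamma}\omega_{ab}\Big)\,\mathbb E_\pm\Big[\chi_I\prod_{ab\in\Gamma}G(\tau_a,\tau_b)\Big].\tag{5}$$
This is a polynomial in $k$ of degree at most $j$. Only forests contribute to its constant term. By $D$-equivalence, that term is the same for both kernels.

Let $Q=D^2$ and $k\le D^5$. Build a sequence of $Q$ pairs one pair at a time. A new pair can increase $\operatorname{cyc}$, by one, only if both its endpoints have already appeared. There are at most $4Q^2$ such pairs. Therefore
$$\mathbb E_{\pm,k}Y_I^Q\le(16L)^Q\Big(D+\frac{4kQ^2\Delta}m\Big)^Q\le(32LD)^Q.$$

For $y\ge0$, the Taylor polynomial of $e^{-y}$ of degree $Q-1$ has error at most $y^Q/Q!$. By (4), substituting it for each $e^{-Y_I}$ changes $\mathbb E_{\pm,k}P$ by at most
$$2m(2M+1)^D(32eL/D)^{D^2}\le1.$$
By (5), there is thus a polynomial $g$ of degree less than $Q$ with $g(0)=0$ and
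$$\big|g(k)-(\mathbb E_{+,k}P-\mathbb E_{-,k}P)\big|\le2\qquad(k=1,\dots,D^5).$$

In particular, $|g|\le5m$ at all integers in $[0,D^5]$. In the supremum norm on this interval, Markov's polynomial inequality gives
$$\|g'\|\le\frac{2Q^2}{D^5}\|g\|=\frac2D\|g\|.$$
Since $\|g\|\le5m+\|g'\|/2$, we get $\|g\|\le10m$, and hence $g(1)\le20m/D$. But (2) and (3) give $g(1)\ge m/(100L)$. As $D=2^L$, this is a contradiction.

**Step 3: duality.** We have shown that the best uniform approximation error of $F$ in degree $D$ exceeds $m/(200L)$. By linear programming duality, there is a function $h$ on the cube that is orthogonal to all polynomials of degree at most $D$ and satisfies
$$\sum|h|=1,\qquad \sum hF\ge \frac m{200L}.$$
Let $\Pi_+$ and $\Pi_-$ be twice its positive and negative parts. They are probability distributions with the same marginals on any $D$ coordinates. Their means of $F$ differ by at least $m/(100L)\ge ML^{-20}$. ∎

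## 4. Realizing maximum flow as a transport cost

Take $L=\lceil\log_2(2\log n)\rceil$, so that $D\ge2\log n$, and use the network of Proposition 3. Choose $K\in[L,L+3]$ with $K\equiv1\pmod4$. Set
$$R=2M+1,\qquad w=\begin{cases}2R,&p=1,\\2\lceil R^{1/(p-1)}\rceil,&p>1,\end{cases}\qquad B=2MRw^d,\qquad J=\lceil n/B\rceil.$$
We have $B\le e^{O(L)}=(\log n)^{O(1)}$. For large $n$, it follows that
$$K!\ge eB,\qquad M^d\le J\le n,\qquad n\le JB\le2n.\tag{6}$$
We use $J$ copies of the network, called *blocks*, with inputs $\theta^1,\dots,\theta^J$. We suppress the block index when possible.

### 4.1 A circulation and its potential

Add $M$ *return arcs* from $t$ to $s$ to each block. Give an original arc the cost $c_e=1-\theta_e$, and a return arc the cost $c_e=-1$.

Complete an integral maximum flow through the open arcs to a circulation $j_e\in\{0,1\}$, using the return arcs. Let $u=0$ on the source side of a minimum cut and $u=1$ on the other side. Write $\nabla_e=u(\text{head of }e)-u(\text{tail of }e)$. Then
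$$\sum_ec_ej_e=-F(\theta),\qquad \nabla_e>c_e\Rightarrow j_e=1,\qquad \nabla_e<c_e\Rightarrow j_e=0.\tag{7}$$
For open arcs, the implications follow from the max-flow min-cut theorem. Closed arcs have $j_e=0$ and $\nabla_e\le c_e$. Return arcs have $\nabla_e=c_e$.

### 4.2 The layout

The layout does not depend on the inputs. Each arc is represented by $R$ copies, placed in parallel if $p=1$ and in series if $p>1$.

**Drawing.** Number the arcs of a block $e=1,\dots,2M$, and number its nodes by distinct integers $v\in[2M]$. In $\mathbb Z^3$, represent $e$ by the $R$ vertical *rungs* joining $(i,e,0)$ to $(i,e,1)$, for $1\le i\le R$.

- If $p=1$, join consecutive bottom endpoints and consecutive top endpoints. Orient all rungs upward.
- If $p>1$, join rungs $i$ and $i+1$ at the top for odd $i$ and at the bottom for even $i$. Orient the rungs along the resulting path from $(1,e,0)$ to $(R,e,1)$.

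Represent node $v$ by the segment from $(-v,1,1)$ to $(-v,2M,1)$. If $e$ goes from $v$ to $v'$, add the two polygonal paths
$$(-v,e,1),\ (-v,e,0),\ (1,e,0)\qquad\text{and}\qquad(R,e,1),\ (R,e,2),\ (-v',e,2),\ (-v',e,1).$$

Regard the drawing as a graph of unit lattice edges. Deleting the rungs leaves disjoint trees of diameter $O(R)$. There is one tree for each node. If $p>1$, there are also the single edges between consecutive rungs. Choose a root in each tree.

The drawing has dimensions $O(M)\times O(M)\times O(1)$. Since $J\ge M^d$, we can place $J$ disjoint translates in a cube of $\mathbb Z^d$ of side $O((JM^2)^{1/d})$. Dilate everything by $\Lambda=10dw$. From now on, edges, rungs and trees of the drawing mean the dilated ones.

**Strands.** For each rung, let $I$ be its middle segment of length $w$. Its endpoints are lattice points because $w$ is even. Take the $w^{d-1}$ translates $I+z$, where $z_3=0$ and the other coordinates of $z$ lie in $\{0,\dots,w-1\}$. Their convex hull is the rung's *box*. It lies within $\sqrt d\,w$ of the rung's midpoint.

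For each translate, form a directed path called a *strand*:

1. Start at the root of the tree at the beginning of the rung. Follow the tree and the rung to the beginning of $I$.
2. Follow a shortest lattice path to the beginning of $I+z$.
3. Traverse $I+z$.
4. Follow a shortest lattice path to the end of $I$. Continue along the rung and the next tree to its root.

Divide each strand into *steps*. These are unit lattice edges, except that when $p=1$ each tree edge is a single step of length $\Lambda$. The steps in item 3 are *batteries*. Other steps may coincide and are counted with multiplicity. No other step coincides with a battery.

Each arc has $Rw^d$ batteries, so each block has $B$. The total number of steps is $O(JB)$, as follows. Each strand has $O(w)$ steps outside the trees. If $p=1$, it has $O(R)=O(w)$ steps inside them. If $p>1$, strands of the first and last rung of an arc have $O(Rw)$ such steps, and the others have $O(w)$. In both cases an arc accounts for $O(Rw^d)$ steps.

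By (6), the whole layout fits in a cube of side
$$S=Cn^{1/d}.$$

**Flow and potential.** Give every strand of arc $e$ the flow $j_e$. This flow is conserved everywhere, including at the roots.

Define a function $U$ on the drawing and the boxes. On the tree of node $v$, set $U=wu(v)$ if $p=1$, and $U=Rwu(v)$ if $p>1$. Let $U$ also be constant on each intermediate tree, with values chosen so that it changes by $w\nabla_e$ across each rung of $e$. On a rung and its box, let $U$ depend only on the third coordinate. It is linear along $I$ and constant before and after $I$.

Thus $0\le U\le w^p$. It changes by $\nabla_e$ across a battery of $e$ and is constant on every other step.

**Lemma 4.**

1. For endpoints $x,z$ of steps, $|U(x)-U(z)|\le|x-z|^p$.
2. Let $y$ be the midpoint of a tree edge. Let $z$ lie in the drawing or a box, but not in the interior of that edge. Then $|z-y|\ge\Lambda/2$. If $|z-y|<\Lambda/2+w$, then $z$ lies in no box and $U(z)=U(y)$.

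*Proof.* Disjoint edges are at distance at least $\Lambda$. The midpoint of an edge is at distance at least $\Lambda/2$ from every other edge, and at least $\Lambda/\sqrt2$ from every other midpoint.

For part 1, the range of $U$ handles $|x-z|\ge w$. Suppose that $1\le|x-z|<w$. A box is more than $w$ away from other boxes and from all edges except its own rung. There are therefore two possibilities. The points may lie on a single edge together with its box, where $U$ is 1-Lipschitz. Otherwise they lie on two edges within $w$ of a common vertex, where $U$ is constant.

For part 2, every box is at distance at least $\Lambda/\sqrt2-\sqrt d\,w\ge\Lambda/2+w$ from $y$. It remains to consider an adjacent edge. A point on it at distance $\ell$ from the common vertex is at least $(\Lambda^2/4+\ell^2)^{1/2}$ from $y$. If its distance from $y$ is less than $\Lambda/2+w$, then $\ell<\Lambda/2$ and the point is outside the boxes. Hence $U$ has the same value there as at the common vertex. ∎

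### 4.3 The measures

Put $\varepsilon=c_0/(K+1)$ and $\kappa=(2^p-1)\varepsilon^p$, where $c_0\le1/300$ is a sufficiently small constant. Note that $\kappa(K+1)\le2^pc_0$.

We use two kinds of *elements*, each placed on a directed segment from $x$ to $x'$.

- A **link** has supply 1 at $x'$ and demand 1 at its midpoint.
- A **cell** has length $3\varepsilon$ and a parameter $\xi$ with $1\le|\xi|\le K$. It has supply $K$ at each endpoint. At distances $\varepsilon$ and $2\varepsilon$ from $x$, it has demands $K+\xi$ and $K-\xi$, respectively.

Every step other than a battery is a link. A battery consists of a link, then $K+1$ consecutive cells centred at the battery's midpoint, then another link. Endpoints of elements are called *sites*.

To choose the cell parameters, let $\zeta_i=K\cos(2\pi i/K)$ for $1\le i\le K$. Then
$$1\le|\zeta_i|\le K,\qquad \sum_i\operatorname{sgn}\zeta_i=1,\qquad \sum_i\zeta_i^l=0\quad\text{for odd }l<K.\tag{8}$$
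The first statement follows from $|\cos(2\pi i/K)|\ge\sin(\pi/(2K))\ge1/K$. The second uses $K\equiv1\pmod4$. For the third, expand the cosine power into exponentials; no resulting frequency is divisible by $K$.

In a battery of an original arc $e$, set $\xi_0=-1$ and let $(\xi_1,\dots,\xi_K)$ be a permutation of $(2\theta_e-1)\zeta$. For a return arc, set $\xi_0=1$ and use a permutation of $\zeta$. The permutations may differ between batteries. In every case,
$$\sum_{i=0}^K\operatorname{sgn}\xi_i=-2c_e.\tag{9}$$

Sum the supplies and demands of all elements. They have the same fixed total mass $Z$, with
$$2K^2JB\le Z\le CK^2JB.\tag{10}$$
Divide masses by $Z$, shrink space by $S$, and translate into $[0,1]^d$. Let $\mu$ be the resulting supply measure and $\nu$ the demand measure. The measure $\mu$ is fixed. Only $\nu$ depends on the inputs and permutations.

**Proposition 5.** Let $\bar F=(JM)^{-1}\sum_{b=1}^JF(\theta^b)$. For all inputs and permutations,
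$$W_p^p(\mu,\nu)=C_n-\gamma\bar F,\qquad \gamma=\frac{\kappa JB}{ZS^p}\ge cS^{-p}L^{-p-2},\tag{11}$$
where $C_n$ does not depend on them. If $p>1$, an optimal plan moves no mass farther than $1/S$.

*Proof.* We work before normalization and give a transport plan with a dual certificate.

**The plan.** Consider an element from $x$ to $x'$ on a strand with flow $j\in\{0,1\}$.

In a link, send $j$ from $x$ and $1-j$ from $x'$ to the midpoint. The cost does not depend on $j$.

In a cell, send $K+j$ from $x$ and $K-j$ from $x'$, serving the nearer demand point first. If $\xi>0$, then $x'$ sends $\xi-j$ to its farther demand point. If $\xi<0$, then $x$ sends $j-\xi$ to its farther demand point. The cost is
$$2K\varepsilon^p+\kappa|\xi-j|=2K\varepsilon^p+\kappa|\xi|-\kappa j\operatorname{sgn}\xi.$$

Each element draws $j$ more than its own supply from its tail, and $j$ less from its head. Flow conservation therefore makes the plan feasible.

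By (9), a battery of $e$ costs a fixed amount plus $2\kappa c_ej_e$. By (7), the total cost is a fixed amount minus $2\kappa Rw^d\sum_bF(\theta^b)$. After normalization this is (11), and the bound on $\gamma$ follows from (10). If $p>1$, all steps have length 1, which gives the bound on displacements. It remains to prove optimality.

**The certificate.** Set $\varphi=2\kappa U$ at endpoints of steps. Inside a battery, keep $\varphi$ constant across the first link, and change it by $-\kappa\operatorname{sgn}\xi$ across each cell. By (9), its change across the last link is $2\kappa(\nabla_e-c_e)$. Every site $x$ is within distance 1 of a step endpoint $\bar x$ such that
$$|\varphi(x)-2\kappa U(\bar x)|\le\kappa(K+1).\tag{12}$$

We claim that, whenever the plan sends mass from $x$ to $y$,
$$|x-y|^p+\varphi(x)\le|z-y|^p+\varphi(z)\qquad\text{for every site }z.\tag{13}$$
Given this, put $\psi(y)=\min_z(|z-y|^p+\varphi(z))$. Then $\psi(y)-\varphi(x)\le|x-y|^p$ everywhere, with equality on the plan. Weak duality proves optimality.

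To prove (13), fix an element responsible for the shipment. There are four cases.

*Case 1: $z$ is an endpoint of that element.* On a link, $\varphi$ agrees at the two endpoints unless it is the last link of a battery. In that case, (7) says that the plan uses an endpoint with the smaller value of $\varphi$. On a cell, the change $-\kappa\operatorname{sgn}\xi$ makes the endpoints tie at the demand point that both may serve. At the other demand point, the nearer endpoint is better.

*Case 2: $z$ is elsewhere on the same battery.* Move from the element toward $z$, one element at a time. Each move starts at distance at least $\varepsilon$ from $y$. Crossing a cell increases the distance cost by at least $(4^p-1)\varepsilon^p\ge\kappa$ and changes $\varphi$ by $\pm\kappa$. Crossing a link increases it by at least $0.49^p$ and changes $\varphi$ by at most $4\kappa$. For small $c_0$, the sum in (13) never decreases, so Case 1 applies.

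*Case 3: the element lies on a unit step that does not contain $z$.* Put $\ell=|z-y|$. Every site is a lattice point or lies within $1/200$ of the midpoint of a battery.

If the step is a link, then $|x-y|=1/2$ and $\ell\ge1/\sqrt2-1/200>0.7$. If it is a battery, then $|x-y|\le1/4$ and $\ell\ge1/2-1/200$. In both cases, $\ell\ge0.49$ and $|x-y|\le5\ell/7$. By Lemma 4(1) and (12),
$$|\varphi(x)-\varphi(z)|\le2\kappa(\ell+3)^p+2\kappa(K+1)\le C_pc_0\,\ell^p.$$
For small $c_0$, this is at most $(1-(5/7)^p)\ell^p$, which proves (13).

*Case 4: $p=1$ and the element is a link of length $\Lambda$.* There are no sites in its interior. Apply Lemma 4(2). If $|z-y|<\Lambda/2+w$, then $\varphi(z)=\varphi(x)$ and $|z-y|\ge|x-y|$. Otherwise the additional distance is at least $w$, while
$$|\varphi(z)-\varphi(x)|\le2\kappa w+\kappa(K+1)\le w.$$
This proves (13) in all cases. ∎

## 5. Proof of Theorem 1

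Define two priors on $\nu$. Draw $\theta^1,\dots,\theta^J$ independently, all from $\Pi_+$ or all from $\Pi_-$. Choose the permutation in every battery independently and uniformly. Since $\mu$ is fixed, its samples carry no information.

**Lemma 6.** The two resulting laws of $n$ samples from $\nu$ have total variation distance at most $1/n$.

*Proof.* Call the demand points of cells $1,\dots,K$ of a battery its *hidden region*. These regions are disjoint. Each has fixed probability $2K^2/Z\le1/n$, and $\nu$ is fixed outside them. The allocation of sample indices to the regions and their complement therefore has the same law for every $\nu$. Condition on this allocation.

Suppose a region receives $l<K$ samples. Given its parameters, the probability of any particular outcome is a product of $l$ factors of the form $(K\pm\xi_i)/(2K^2)$. Averaging a monomial over permutations gives a homogeneous symmetric polynomial.

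In even degree, this polynomial has the same value at $\zeta$ and $-\zeta$. In odd degree below $K$, it vanishes at both. Indeed, every term in its expansion in power sums contains an odd power sum of order below $K$, which is zero by (8). Hence the law of the samples in this region does not depend on $\theta_e$.

Call a region *crowded* if it receives at least $K$ samples. Given the inputs and the allocation, different regions are independent. Suppose each block has fewer than $D$ crowded regions. Then the conditional sample law depends on fewer than $D$ coordinates of each $\theta^b$. Its averages under the two priors agree, by Proposition 3.

Any $D$ specified regions are all crowded with probability at most
$$\frac{n^{KD}}{(K!)^D}\,n^{-KD}=(K!)^{-D}.$$
By (6), the probability that some block has $D$ crowded regions is at most
$$J(B/K!)^D\le ne^{-D}\le1/n.\qquad∎$$

The means of $\bar F$ under the two priors differ by at least $L^{-20}$. Its variance under either prior is at most $1/J$. It is therefore within $L^{-20}/4$ of its mean with probability $1-o(1)$.

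Any estimator of $\bar F$ gives a test between the priors, by thresholding at the midpoint of the two means. By Lemma 6, the two error probabilities of this test sum to at least $1-1/n$. Under one of the priors, the estimator consequently errs by at least $L^{-20}/4$ with probability at least $1/3$. Thus, over our family of measures,
$$\inf_{\hat F}\sup_\nu\mathbb E|\hat F-\bar F|\ge L^{-20}/12.\tag{14}$$
By (11), the minimax risk for $W_p^p$ on this family is at least
$$cS^{-p}L^{-p-22}.\tag{15}$$
Recall that $S\asymp n^{1/d}$ and $L\asymp\log\log n$. This proves (b) for $p\le2$, and (a) for $p=1$.

**Part (a) for $p>1$.** On our family, $W_p\le1/S$. We may restrict estimators to $[0,1/S]$, where $|a^p-b^p|\le pS^{1-p}|a-b|$. By (15), the risk for $W_p$ is at least $cS^{-1}L^{-p-22}$.

**Part (c), and part (b) for $p>2$.** Use the family constructed for exponent 2. Let
$$A=a_0\operatorname{diag}\big((p-1)^{-1/2},1,\dots,1\big),$$
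where $a_0>0$ is a small constant. Let $\mu'$ and $\nu'$ be the images of $\mu$ and $\nu$ under $x\mapsto Ax$ and $y\mapsto e_1+Ay$. They lie in the required balls.

Taylor expansion on $[-1,1]^d$ gives
$$|e_1+Az|^p=1+p(Az)_1+\tfrac12pa_0^2\,h(z),$$
where
$$h(z)=|z|^2(1+O(|z|)),\qquad h(z)\ge|z|^2/2.$$
The mean of $\nu$ is fixed, because $\sum_{i=1}^K\xi_i=0$ in every battery. Therefore
$$W_p^p(\mu',\nu')=\text{constant}+\tfrac12pa_0^2\,T_h(\mu,\nu),$$
where $T_h$ is the optimal transport cost for $h(y-x)$.

Put $\eta=w/S$. The plan of Proposition 5 gives $T_h\le(1+C\eta)W_2^2$.

For the reverse bound, (12) shows that the oscillation of $\varphi$ before rescaling is at most $w^2$. The rescaled dual potentials thus satisfy
$$\psi(y)-\varphi(x)\le\min(|y-x|^2,\,2\eta^2).$$
Also $h(z)\ge(1-C\eta)\min(|z|^2,2\eta^2)$, as one sees by treating $|z|\le2\eta$ and $|z|>2\eta$ separately. Multiplying the potentials by $1-C\eta$ gives $T_h\ge(1-C\eta)W_2^2$.

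Since $W_2^2\le S^{-2}$, we conclude that
$$W_p^p(\mu',\nu')=C_n'-\gamma'\bar F+O(wS^{-3}),\qquad \gamma'\ge cS^{-2}L^{-4}.$$
The error term is $o(S^{-2}L^{-24})$, because $w=(\log n)^{O(1)}$. By (14), the risk for $W_p^p(\mu',\nu')$ is at least $cS^{-2}L^{-24}$.

A fixed similarity maps both balls into $[0,1]^d$, which proves (b) for $p>2$. Finally, $W_p(\mu',\nu')\le3/2$, and $x\mapsto x^p$ is Lipschitz on $[0,3/2]$. The same lower bound therefore holds for $W_p(\mu',\nu')$, which proves (c). ∎

## References

1. S. Aaronson and Y. Shi. Quantum lower bounds for the collision and the element distinctness problems. *J. ACM*, 2004.
2. S. Behnezhad, M. Roghani and A. Rubinstein. Local computation algorithms for maximum matching: new lower bounds. *FOCS*, 2023.
3. T. Cai and M. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.*, 2011.
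4. L. Chizat, P. Roussillon, F. Léger, F.-X. Vialard and G. Peyré. Faster Wasserstein distance estimation with the Sinkhorn divergence. *NeurIPS*, 2020.
5. N. Fournier and A. Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. *Probab. Theory Related Fields*, 2015.
6. K. Fukuchi and J. Sakuma. Minimax optimal estimators for additive scalar functionals of discrete distributions. arXiv:1701.06381, 2017.
7. J. Jiao, Y. Han and T. Weissman. Minimax estimation of the $L_1$ distance. *IEEE Trans. Inform. Theory*, 2018.
8. J. Jiao, K. Venkat, Y. Han and T. Weissman. Minimax estimation of functionals of discrete distributions. *IEEE Trans. Inform. Theory*, 2015.
9. M. Kapralov, S. Mitrović, A. Norouzi-Fard and J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. arXiv:1907.05725, 2019.
10. K. Kato and B. Wang. Minimax rates for estimating optimal transport distances with vanishing separation. arXiv:2611.37713, 2026.
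11. O. Lepski, A. Nemirovski and V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields*, 1999.
12. T. Liang. On the minimax optimality of estimating the Wasserstein metric. arXiv:1908.10324, 2019.
13. T. Manole and J. Niles-Weed. Sharp convergence rates for empirical optimal transport with smooth costs. *Ann. Appl. Probab.*, 2024.
14. J. Niles-Weed and P. Rigollet. Estimation of Wasserstein distances in the spiked transport model. *Bernoulli*, 2022.
15. L. Valiant. A scheme for fast parallel communication. *SIAM J. Comput.*, 1982.
16. Y. Wu and P. Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. *IEEE Trans. Inform. Theory*, 2016.
17. Y. Wu and P. Yang. Chebyshev polynomials, moment matching, and optimal estimation of the unseen. *Ann. Statist.*, 2019.
18. M. Zhandry. How to construct quantum random functions. *FOCS*, 2012.
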